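\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{cite}

\newcounter{abschnitt}
\numberwithin{equation}{abschnitt}
\newcommand{\sect}[1]{\vspace{0.8cm}\stepcounter{abschnitt}%
\centerline{\large\bf \arabic{abschnitt}. #1}\nopagebreak\vspace{0.5cm}}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[abschnitt]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{satz}[lem]{Theorem}
\newcommand{\cit}[1]{\textbf{\cite{#1}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\MVal}{\mathbf{MVal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MD}{\mathsf{D}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\blacksquare$\vspace{0.3cm}}

\begin{document}
\sloppy

\begin{center}
\begin{LARGE} Mixed Volumes and Minkowski Valuations \end{LARGE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize{\noindent{\bf Abstract.} The monotone rigid motion compatible Minkowski valuations are classified in terms of mixed volumes with bodies of revolution, and every continuous one is shown to be a difference of two monotone ones. We also disprove a conjectured Brunn--Minkowski type inequality for these valuations in all cases which were open.}
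\end{quote}

\sect{Introduction}

Hadwiger's characterization of the intrinsic volumes \cit{Had} is the model for classification results on valuations. It expresses every continuous, or monotone, rigid motion invariant valuation by one formula, and it says which coefficients occur. Ludwig \cit{Lud} proved results of this kind for convex body valued valuations compatible with the special linear group. Those which merely intertwine rotations form an infinite dimensional cone. Its study goes back to Schneider \cit{Sch74} and has produced several representation formulas, but little is known about which data in these formulas yield convex bodies. In this paper we answer this question for all monotone valuations, and we determine the linear span of the whole cone.

Let $\K^n$ be the set of convex bodies in $\mathbb{R}^n$, $n\geq 3$, with the Hausdorff metric. We write $h(K,\cdot)$ for the support function of $K$, $V(K)$ for its volume, and $B$ for the unit ball.

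\vspace{0.3cm}
\noindent{\bf Definition} \emph{A Minkowski valuation is a map $\Phi:\K^n\to\K^n$ such that $\Phi(K\cup L)+\Phi(K\cap L)=\Phi K+\Phi L$ if $K\cup L$ is convex. It is monotone if $K\subseteq L$ implies $\Phi K\subseteq\Phi L$, and monotone up to translations if $K\subseteq L$ implies $\Phi K\subseteq \Phi L+x$ for some $x=x(K,L)\in\mathbb{R}^n$.}
\vspace{0.3cm}

Let $\MVal$ be the cone of continuous, translation invariant and $\mathrm{SO}(n)$ equivariant Minkowski valuations, and $\MVal_i$ the subcone of those homogeneous of degree $i$. Schuster \cit{Schu10} represented the smooth even members of $\MVal_i$ by convolutions of projection functions with Crofton measures. Hofst\"atter, Kniefacz and Schuster \cit{HKS} removed the smoothness by admitting distributions. Schuster and Wannerer \cit{SW} proved that for every $\Phi\in\MVal$ there are constants $c_0,c_n\geq0$ and zonal signed measures $f_i$ on $S^{n-1}$ such that
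\begin{equation}\label{SW}
h(\Phi K,\cdot)=c_0+\sum_{i=1}^{n-1}S_i(K,\cdot)\ast f_i+c_nV(K),
\end{equation}
where $S_i(K,\cdot)$ is the area measure of order $i$. For homogeneous $\Phi$, the regularity of $f_i$ was improved by Dorrek \cit{Dor} and by Brauner and Ortega-Moreno \cit{BO1}. The real-valued valuations $h(\Phi\,\cdot\,,u)$ belong to a class which was described by Knoerr \cit{Kno} and by Brauner, Hofst\"atter and Ortega-Moreno \cit{BHO}.

None of these results decides when the right side of (\ref{SW}) is a support function. Necessary and sufficient conditions were known for weakly monotone valuations of degree $1$, by Kiderlen \cit{Kid}, and for even valuations of degree $n-1$, by Schuster \cit{Schu07}. For the examples known in the other degrees see \cit{BHO2}.

Fix $e\in S^{n-1}$. A \emph{body of revolution} is a convex body $L$ which is invariant under the rotations fixing $e$. We put $L(u)=\vartheta L$, where $\vartheta\in\mathrm{SO}(n)$ and $\vartheta e=u$. For the disk $D=B\cap e^\perp$ this gives $D(u)=B\cap u^\perp$. In a mixed volume, $K[i]$ stands for $i$ copies of $K$. Our main result is a classification which assumes neither smoothness, evenness, homogeneity nor continuity.

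\begin{theorem}\label{thm1}
For all $c_0,c_n\geq0$ and all bodies of revolution $L_1,\ldots,L_{n-1}$, the formula
\begin{equation}\label{main}
h(\Phi K,u)=c_0+\sum_{i=1}^{n-1}V\big(K[i],L_i(u),D(u)[n-1-i]\big)+c_nV(K)
\end{equation}
defines a monotone $\Phi\in\MVal$. Conversely, every monotone, translation invariant and $\mathrm{SO}(n)$ equivariant Minkowski valuation is of this form. The constants are unique, and the $L_i$ are unique up to translations.
\end{theorem}

A segment $L_i$ gives the projection body operator of order $i$, and $L_i=D$ gives the even part of a mean section operator of Goodey and Weil \cit{GW}; see \cit{BOS}. The main difficulty is to prove that (\ref{main}) is a support function for \emph{every} choice of the $L_i$. The same mixed volumes describe all of $\MVal$.

\begin{theorem}\label{thm2}
For every $\Phi\in\MVal$ there are $\Phi',\Phi''$ of the form {\rm(\ref{main})} such that $\Phi+\Phi'=\Phi''$.
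\end{theorem}

Thus the linear span of $\MVal$ consists precisely of the expressions (\ref{main}) with real constants and formal differences of bodies of revolution. In particular, the regularity of the data in this representation cannot be improved.

The mean section operators themselves are monotone only up to translations, and we classify this larger class as well. A \emph{profile} is a continuous, even, $2\pi$-periodic function $g$. Using mixed area measures, we define
\[
\Psi_{i,g}(K,u)=\int_{S^{n-1}}g(\arccos u\cdot v)\,dS\big(K[i],D(u)[n-1-i],v\big).
\]

\begin{theorem}\label{thm3}
Let $1\leq i\leq n-1$ and $m=n-1-i$. Suppose that a profile $g$ satisfies, for some $a\in\mathbb{R}$ and in the sense of distributions,
\begin{align}
g''+g+(m+1)a\cos\theta\,|\sin\theta|^m&\geq0\quad\mbox{on }\mathbb{R},\label{c1}\\
g\sin\theta+g'\cos\theta+a\cos\theta\sin^{m+1}\theta&\geq0\quad\mbox{on }(0,\pi),\mbox{ if }i\geq2.\label{c2}
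\end{align}
Then $h(\Phi K,\cdot)=\Psi_{i,g}(K,\cdot)$ defines $\Phi\in\MVal_i$, and $\Phi$ is monotone up to translations. Every member of $\MVal$ which is monotone up to translations is a sum of such valuations and of $K\mapsto(c_0+c_nV(K))B$, where $c_0,c_n\geq0$. Every member of $\MVal_{n-1}$ is monotone up to translations.
\end{theorem}

For $i=1$ this recovers Kiderlen's theorem, and for $i=n-1$ it classifies $\MVal_{n-1}$ completely. It also shows that valuations which are monotone up to translations are sums of homogeneous Minkowski valuations. Such a decomposition was asked for in \cit{Schu10}, and Dorrek \cit{Dor} showed that it does not exist in general. For $i\leq n-2$, there are members of $\MVal_i$ which are not monotone up to translations (see \cit{Dor} and Section~6). Theorem~\ref{thm2} represents them, but we do not determine which differences of this kind occur.

Let $V_j$ be the $j$th intrinsic volume. Schuster \cit{Schu10} conjectured that every $\Phi\in\MVal_i$, $2\leq i\leq n-1$, satisfies
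\begin{equation}\label{BM}
V_j(\Phi(K+L))^{1/ij}\geq V_j(\Phi K)^{1/ij}+V_j(\Phi L)^{1/ij}
\end{equation}
for all $1\leq j\leq n$ and all $K,L$ with interior points. The inequality is known for $j\leq i+1$ by \cit{Schu10,PS,BPSW}. It is known for all $j$ in the case of projection bodies \cit{Lut}, of valuations derived from $\MVal_{n-1}$ \cit{Schu06}, and of mean section bodies \cit{BO2,BOS}. We show that the conjecture fails for every pair $(i,j)$ with $j>i+1$.

\begin{theorem}\label{thm4}
Let $2\leq i\leq n-2$. There is an even $\Phi\in\MVal_i$, with smooth $f_i$ in {\rm(\ref{SW})}, for which {\rm(\ref{BM})} fails for every $j\in\{i+2,\ldots,n\}$.
\end{theorem}

\sect{Background material}

We collect here the facts on mixed area measures and spherical convolutions which are needed later. Our general reference is Schneider's book \cit{Sch}.

For $h\in C^2(S^{n-1})$ let $R_h=\nabla^2h+hI$, where $\nabla$ is the covariant derivative. Then $h$ is a support function if and only if $R_h\geq0$. We abbreviate $R_K=R_{h(K,\cdot)}$. A body $K$ is \emph{smooth} if $h(K,\cdot)\in C^\infty(S^{n-1})$, and of class $C^\infty_+$ if, in addition, $R_K>0$.

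The restriction of $S(K_1,\ldots,K_{n-1},\cdot)$ to an open set depends only on the support functions on this set. Where these are smooth, it has the mixed discriminant $\MD(R_{K_1},\ldots,R_{K_{n-1}})$ as its density. The mass of a point $v$ is the mixed volume of the faces with normal $v$. Mixed area measures are \emph{centered}, that is, they annihilate linear functions. For smooth functions, the integral $\int h_0\,\MD(R_{h_1},\ldots,R_{h_{n-1}})\,dv$ is symmetric in $h_0,\ldots,h_{n-1}$. The cofactor matrix of $R_h$ is divergence free wherever $h$ is smooth \cit{CY}.

Throughout, $1\leq i\leq n-1$ and $m=n-1-i$. Let $R,A$ be symmetric operators on $v^\perp$, and fix an orthonormal eigenbasis of $R$. Then
\begin{equation}\label{trace}
\MD(R[i-1],A,I[m])=\frac{(i-1)!\,m!}{(n-1)!}\sum_{|J|=i-1}\varrho_J\,\tr_{W_J}A.
\end{equation}
Here $\varrho_J$ is the product of the eigenvalues indexed by $J$, and $W_J$ is the $(m+1)$-dimensional span of the remaining eigenvectors.

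If $E$ is a $d$-dimensional subspace and $Q$ is a unit cube in $E^\perp$, then, by \textbf{\cite[\textnormal{Theorem 5.3.1}]{Sch}},
\begin{equation}\label{proj}
S(Q[n-d],K_1,\ldots,K_{d-1},\cdot)=\binom{n-1}{d-1}^{-1}S^E(K_1|E,\ldots,K_{d-1}|E,\cdot),
\end{equation}
where the measure on the right is formed in $E$.

We use the coordinates
\[
v=te+sy,\qquad t=\cos\theta,\quad s=\sin\theta,\quad 0\leq\theta\leq\pi,\quad y\in S^{n-1}\cap e^\perp.
\]
Primes denote derivatives with respect to $\theta$, and $b_1=\nabla\theta=-se+ty$. A function $f$ is \emph{zonal} if it depends only on $\theta$. Its rotated copy $f_u$ with pole $u$ satisfies $f_u(v)=f_v(u)$, and $(\mu\ast f)(u)=\int f_u\,d\mu$ for a measure $\mu$. For smooth zonal $f$ we put
\begin{equation}\label{pq}
q=f+f'\cot\theta,\qquad p=f''+f+mq.
\end{equation}
The operator $R_f$ has the eigenvalue $p-mq$ in the direction $b_1$, and the eigenvalue $q$ on $b_1^\perp$. Since $f_u(v)=f_v(u)$, it follows that
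\begin{equation}\label{hess}
R_{\mu\ast f}(e)=\int_{S^{n-1}}\big((p-mq)\,y\otimes y+q\,(I-y\otimes y)\big)\,d\mu(v).
\end{equation}

Let $\eta_k\geq0$ be smooth zonal functions with integral $1$ whose supports shrink to $e$. Convolution with $\eta_k$ maps support functions to support functions \textbf{\cite[\textnormal{Proposition 3.2}]{Kid}}. Thus, for $\Phi\in\MVal$,
\begin{equation}\label{smooth}
h(\Phi^kK,\cdot)=h(\Phi K,\cdot)\ast\eta_k
\end{equation}
defines $\Phi^k\in\MVal$. It has the form (\ref{SW}) with the same constants and with smooth $f_i$. We have $\Phi^kK\to\Phi K$ and $\|\Phi^k\|\leq\|\Phi\|$, where $\|\Phi\|=\sup\{\|h(\Phi K,\cdot)\|_\infty:K\subseteq B\}$. Homogeneity and both kinds of monotonicity pass from $\Phi$ to $\Phi^k$. Convolving with $\eta_k$ and adding a small ball also approximates bodies by bodies of class $C^\infty_+$, and this preserves inclusions and bodies of revolution.

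Finally, we need two results on real-valued valuations. Monotone translation invariant valuations are continuous, by McMullen \cit{McM}. The valuation $\Psi_{i,g}(\cdot,e)$ determines $g$ up to a multiple of $\cos\theta$, by \textbf{\cite[\textnormal{Theorem A}]{BHO}}.

\sect{Zonal valuations}

In this section we derive identities for the integrals of the minors of $R_K$ over parallels. We then use them to pass between the representation (\ref{SW}) and profiles.

Fix a smooth body $K$ and a unit vector $w\perp e$, and let $P=\mathrm{span}\{e,w\}$. Put $z=y\cdot w$ and $\bar z=\sqrt{1-z^2}$. For $v\notin P$, complete $b_1$ and $b_2=(w-zy)/\bar z$ by a basis $b_3,\ldots,b_{n-1}$ of $P^\perp\cap v^\perp$ to an orthonormal basis of $v^\perp$. Consider the matrix $R$ of $R_K$ in this basis.

Let $\sigma_{12},\sigma_1,\sigma_2,\sigma_0$ be the sums of those principal $i\times i$ minors of $R$ whose index sets meet $\{1,2\}$ in $\{1,2\},\{1\},\{2\},\varnothing$, respectively. Let
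\[
\sigma_*=-\sum_{J\subseteq\{3,\ldots,n-1\},\ |J|=i-1}\det R_{\{1\}\cup J,\{2\}\cup J}.
\]
The $i$th exterior power of $R$ is positive semidefinite. Hence
\begin{equation}\label{CS}
\sigma_{12},\sigma_1,\sigma_2,\sigma_0\geq0,\qquad\sigma_*^2\leq\sigma_1\sigma_2.
\end{equation}
Let $\langle\,\cdot\,\rangle$ denote the integral over the parallel $\{v\cdot e=\cos\theta\}$ with respect to $(n-2)$-dimensional Hausdorff measure. We define functions of $\theta$ by
\begin{align*}
X_1&=\langle\bar z^2\sigma_1\rangle,&X_2&=\langle z^2(\sigma_{12}+\sigma_1)\rangle,&X_3&=\langle\bar z^2\sigma_{12}\rangle,\\
Y_1&=\langle\bar z^2\sigma_0\rangle,&Y_2&=\langle z^2(\sigma_2+\sigma_0)\rangle,&Y_3&=\langle\bar z^2\sigma_2\rangle,\\
X&=X_1+X_2+X_3,&Y&=Y_1+Y_2+Y_3,&Z&=\langle z\bar z\sigma_*\rangle.
\end{align*}
Each of them is $s^{n-2}$ times a smooth function on $[0,\pi]$. Since $m\leq n-2$, this makes all boundary terms at $\theta=0,\pi$ in the integrations by parts below vanish. Note that $X_3=0$ if $i=1$.

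\begin{lem}\label{ident}
On $(0,\pi)$ we have
\begin{align}
(s^{1-m}Y)'&=mts^{-m}X,\label{i1}\\
(s^{1-m}Y_2)'&=s^{-m}(2Z+mtX_2),\label{i2}\\
(s^{2-m}Z)'&=s^{1-m}(X_1-mX_2),\label{i3}\\
(s^{1-m}Y_3)'&=s^{-m}(tX_1+mtX_3-(m+1)Z),\label{i4}\\
Y_1&=(m-1)(Y_2+tZ).\label{i5}
\end{align}
\end{lem}

\pf If $m=0$, only $\sigma_{12}$ is non-zero and all identities are trivial. Let $m\geq1$. For a subspace $E$, the operator $R_{B\cap E}$ is $\|v|E\|^{-1}$ times the orthogonal projection onto $E\cap v^\perp$. Off $E^\perp$, the cofactor matrix of $R_K+\lambda R_{B\cap E}$ is divergence free for all $\lambda$. The same is then true of its coefficient of $\lambda^{m-1}$, which we write as $\|v|E\|^{1-m}T$.

Let $H$ be the projection onto $b_1^\perp$. For $E=e^\perp$ we have $\|v|E\|=s$, and expanding the cofactors gives
\[
T_{11}=\sigma_2+\sigma_0,\quad T_{12}=\sigma_*,\quad T_{22}=\sigma_1,\quad\tr(TH)=m(\sigma_{12}+\sigma_1).
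\]
For $E=P^\perp$ we have $\|v|E\|=s\bar z$ and
\[
T_{11}=\sigma_2,\quad T_{12}=\sigma_*,\quad\tr(TH)=\sigma_1+m\sigma_{12}.
\]
Writing symmetric products by juxtaposition, we have
\[
\nabla b_1=\tfrac ts H,\qquad\nabla z=\tfrac{\bar z}{s}b_2,\qquad\nabla^2z=-\tfrac{z}{s^2}H-\tfrac{2t\bar z}{s^2}\,b_1b_2.
\]
The last formula follows from $\nabla^2(sz)=-szI$. For $\phi\in C_c^\infty(0,\pi)$, the vector fields on the left below therefore have the symmetrized derivatives on the right:
\begin{align*}
\phi\,b_1&:&&\phi'b_1^2+\phi\tfrac tsH,\\
\phi z^2b_1&:&&\phi'z^2b_1^2+\tfrac{2\phi}{s}z\bar z\,b_1b_2+\phi z^2\tfrac tsH,\\
\phi s^2z\nabla z&:&&\phi'sz\bar z\,b_1b_2+\phi(\bar z^2b_2^2-z^2H),\\
\phi\bar z^{m+1}b_1&:&&\bar z^{m-1}\big(\phi'\bar z^2b_1^2-\tfrac{(m+1)\phi}{s}z\bar z\,b_1b_2+\phi\bar z^2\tfrac tsH\big).
\end{align*}
Pair the first three with the divergence free tensor for $E=e^\perp$, and the fourth with that for $E=P^\perp$. The integrals over the sphere vanish. In the fourth case there is no contribution from the circle in $P$, because the tensor applied to the field is $O(\bar z^2)$. Since $\phi$ is arbitrary, we obtain (\ref{i1})--(\ref{i4}).

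By (\ref{i1}), (\ref{i2}) and (\ref{i4}), the derivative of $s^{1-m}Y_1$ is $(m-1)s^{-m}(Z+tX_1)$. By (\ref{i2}) and (\ref{i3}), the derivative of $s^{1-m}(Y_2+tZ)$ is $s^{-m}(Z+tX_1)$. Both functions tend to $0$ as $\theta\to0$, and (\ref{i5}) follows. \qed

The measure $S(K[i],D[m],\cdot)$ has no atoms at $\pm e$, since the faces of $K$ are points. Expanding $\det(R+\lambda H/s)$ and $\det(R+\lambda I)$ thus gives
\begin{equation}\label{dens}
\begin{split}
\binom{n-1}{m}\Psi_{i,g}(K,e)&=\int_0^\pi g\,s^{-m}X\,d\theta,\\
\binom{n-1}{m}\int f\,dS_i(K,\cdot)&=\int_0^\pi f\,(X+Y)\,d\theta.
\end{split}
\end{equation}
Apply the first formula to rotated copies of $K$. It shows that $\Psi_{i,g}(K,\cdot)$ is smooth, and that it depends continuously in $C^2(S^{n-1})$ on $g$ with respect to uniform convergence.

Let $\mathcal{P}$ be the space of profiles for which $g''+g$ is a signed measure. For $g\in\mathcal{P}$, let $\nu$ be the restriction of this measure to $[0,\pi]$, with the atoms at the endpoints halved, and let $r=gs+g't$. Then $\int t\,d\nu=0$, and on $[0,\pi]$,
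\begin{equation}\label{gnu}
g(\theta)=g(0)\cos\theta+\int_{[0,\theta]}\sin(\theta-\alpha)\,d\nu(\alpha),\qquad r(\theta)=\int_{[0,\theta]}t\,d\nu\quad\mbox{a.e.}
\end{equation}
Conversely, each signed measure $\nu$ on $[0,\pi]$ with $\int t\,d\nu=0$ defines a member of $\mathcal{P}$ by (\ref{gnu}). We have $\nu\geq0$ if and only if $g$ is the support function of a planar body symmetric about the axis. Equivalently, $g(\theta)=h(L,v)$ for a body of revolution $L$, and then
\begin{equation}\label{mv}
\Psi_{i,g}(K,u)=nV(K[i],L(u),D(u)[m]).
\end{equation}

The transform in part (a) of the next lemma is due to Brauner, Hofst\"atter and Ortega-Moreno \cit{BHO}. We include the short proof.

\begin{lem}\label{transf}
{\rm(a)} For smooth zonal $f$, let $g=fs^m-mt\int_{\pi/2}^\theta fs^{m-1}$, with $g=f$ if $m=0$. Then $S_i(M,\cdot)\ast f=\Psi_{i,g}(M,\cdot)$ for all $M\in\K^n$. Moreover, $g\in\mathcal{P}$, $d\nu=ps^md\theta$ and $r=qs^{m+1}$.

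{\rm(b)} For each $g\in\mathcal{P}$ there are profiles $g_k$ as in {\rm(a)} such that $g_k\to g$ uniformly, $\nu_k\to\nu$ weakly, and $\int r_kF\,d\theta\to\int rF\,d\theta$ for every bounded measurable $F$.
\end{lem}

\pf (a) The case $m=0$ is clear. Otherwise let $l=\int_{\pi/2}^\theta fs^{m-1}$. By (\ref{i1}),
\[
\int_0^\pi fY\,d\theta=-\int_0^\pi mtl\,s^{-m}X\,d\theta.
\]
The first claim now follows from (\ref{dens}), equivariance and continuity. The derivative $g'=f's^m+msl$ vanishes at $0$ and $\pi$, and direct computation gives $g''+g=ps^m$ and $gs+g't=qs^{m+1}$.

(b) Choose $\nu_k\to\nu$ weakly, with densities in $C_c^\infty(0,\pi)$ and $\int t\,d\nu_k=0$. Define $g_k$ by (\ref{gnu}) with $g_k(0)=g(0)$. The convergence statements follow from (\ref{gnu}) and Fubini's theorem. Near each pole, $g_k$ is a multiple of $t$, and hence so is
\[
f_k=g_ks^{-m}+mt\int_{\pi/2}^\theta g_ks^{-m-1}.
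\]
Thus $f_k$ is smooth, and one checks that it is mapped to $g_k$ in (a). \qed

For $a\in\mathbb{R}$ we put $d\nu_a=d\nu+(m+1)ats^md\theta$ and $r_a=r+ats^{m+1}$. Conditions (\ref{c1}) and (\ref{c2}) then read $\nu_a\geq0$ and $r_a\geq0$. By (\ref{gnu}), for almost all $\theta$,
\begin{equation}\label{ra}
r_a(\theta)=\int_{[0,\theta]}t\,d\nu_a-a\int_0^\theta s^{m+2}=-\int_{[\theta,\pi]}t\,d\nu_a+a\int_\theta^\pi s^{m+2}.
\end{equation}
In particular, for $a=0$ condition (\ref{c1}) implies (\ref{c2}).

\sect{Construction of Minkowski valuations}

The following formula for the second derivatives of $\Psi_{i,g}(K,\cdot)$ is the key to the paper. For Theorems~\ref{thm1} and \ref{thm2} only the case $a=0$ is needed.

\begin{prop}\label{key}
Let $g\in\mathcal{P}$, $a\in\mathbb{R}$, let $K$ be smooth, and put $h=\Psi_{i,g}(K,\cdot)$. Then
\[
\binom{n-1}{m}\,w\cdot R_h(e)w=\int_{[0,\pi]}\frac{\Gamma}{s^m}\,d\nu_a+\int_0^\pi\Big((1+mt^2)r_a+\frac{ma}{m+2}\,ts^{m+3}\Big)\frac{X_3}{s^{m+1}}\,d\theta,
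\]
where $\Gamma=X_2-t(1+t^2)Z+t^2Y_3+s^2Y_2\geq0$.
\end{prop}

\pf By (\ref{CS}),
\[
\Gamma\geq\langle z^2\sigma_1-2|tz\bar z\sigma_*|+t^2\bar z^2\sigma_2\rangle\geq0.
\]
The function $s^{-m}\Gamma$ is continuous on $[0,\pi]$. The function $s^{-m-1}X_3$ is bounded, since $m\leq n-3$ or $X_3=0$. By Lemma~\ref{transf}, we may therefore assume that $h=S_i(K,\cdot)\ast f$ with $f$ smooth.

Put $\tilde p=p+(m+1)at$ and $\tilde q=q+at$, so that $d\nu_a=\tilde ps^md\theta$ and $r_a=\tilde qs^{m+1}$. All integrals in the rest of the proof are over $(0,\pi)$. By (\ref{hess}), and since $S_i(K,\cdot)$ is centered, the left side of the formula is
\[
\int(\tilde p-m\tilde q)(X_2+Y_2)+\tilde q\,(X_1+X_3+Y_1+Y_3).
\]
Subtracting $\int\tilde p\,\Gamma+(1+mt^2)\tilde qX_3$ leaves $\int\tilde p\,tU+\tilde q\,U_1$, where
\begin{align*}
U&=t(Y_2-Y_3)+(1+t^2)Z,\\
U_1&=X_1-mX_2-mt^2X_3+Y_1-mY_2+Y_3.
\end{align*}
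Let $G=s^{1-m}(Y_2-Y_3)$. By (\ref{i2}) and (\ref{i4}),
\begin{equation}\label{G}
s^mG'=(m+3)Z-t(X_1-mX_2)-mtX_3.
\end{equation}
We differentiate $s^{-m}U=\frac tsG+\frac{1+t^2}{s^2}\,s^{2-m}Z$. Using (\ref{G}) and (\ref{i3}), and then (\ref{i5}), we get
\[
s^{m+1}(s^{-m}U)'=Y_3-Y_2+(m-1)tZ+X_1-mX_2-mt^2X_3=U_1.
\]
By (\ref{ra}), $r_a'=\tilde p\,ts^m-as^{m+2}$. Integration by parts therefore yields
\[
\int\tilde p\,tU+\tilde q\,U_1=\int\tilde p\,tU+r_a(s^{-m}U)'=a\int s^2U.
\]
It remains to compute the last integral. By (\ref{i3}),
\[
\int ts^2(X_1-mX_2)=-\int(ts^{m+1})'s^{2-m}Z=\int\big(1-(m+2)t^2\big)s^2Z.
\]
Together with (\ref{G}) this gives
\[
\int ts^2(Y_2-Y_3)=-\frac1{m+2}\int s^{m+2}G'=-\int s^2(1+t^2)Z+\frac m{m+2}\int ts^2X_3.
\]
Hence $\int s^2U=\frac m{m+2}\int ts^2X_3$, which completes the proof. \qed

We can now prove the first assertion of Theorem~\ref{thm3}.

\begin{satz}\label{suff}
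If a profile $g$ satisfies {\rm(\ref{c1})} and {\rm(\ref{c2})}, then $h(\Phi K,\cdot)=\Psi_{i,g}(K,\cdot)$ defines $\Phi\in\MVal_i$, and $\Phi$ is monotone up to translations.
\end{satz}

\pf By (\ref{c1}), $g\in\mathcal{P}$ and $\nu_a\geq0$. So the first integral in Proposition~\ref{key} is non-negative. The second one vanishes if $i=1$. For $i\geq2$ we claim that
\begin{equation}\label{weight}
(1+mt^2)r_a+\frac{ma}{m+2}\,ts^{m+3}\geq0.
\end{equation}
Where $at\geq0$, this follows from (\ref{c2}). Where $a<0<t$, the first formula in (\ref{ra}) gives $r_a\geq|a|\int_0^\theta s^{m+2}$. Since
\[
\Big(\frac m{m+2}\,\frac{ts^{m+3}}{1+mt^2}\Big)'=\frac{m^2t^4+2mt^2-\frac m{m+2}}{(1+mt^2)^2}\,s^{m+2}\leq s^{m+2},
\]
we obtain (\ref{weight}). Where $t<0<a$, we argue in the same way with the second formula in (\ref{ra}).

Thus $R_h(e)\geq0$ for $h=\Psi_{i,g}(K,\cdot)$ and every smooth $K$. Rotating $K$ shows that $R_h\geq0$ everywhere. Hence $\Psi_{i,g}(K,\cdot)$ is a support function for smooth $K$, and by continuity for all $K$. The properties of mixed area measures now give $\Phi\in\MVal_i$.

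Let $K\subseteq L$ be smooth. Put $\eta=h(L,\cdot)-h(K,\cdot)\geq0$ and $K_\lambda=(1-\lambda)K+\lambda L$. For a profile coming from a smooth $f$, the symmetry of mixed volumes gives
\begin{equation}\label{var}
\begin{split}
&\frac d{d\lambda}\Psi_{i,g}(K_\lambda,e)+ia\int\eta\,t\,dS_{i-1}(K_\lambda,\cdot)\\
&\qquad=i\int\eta\,\MD(R_{K_\lambda}[i-1],R_f+atI,I[m])\,dv.
\end{split}
\end{equation}
The trace of $R_f+atI$ over an $(m+1)$-dimensional subspace $W\subseteq v^\perp$ is
\[
\tilde p\,\|b_1|W\|^2+(m+1)\tilde q\,(1-\|b_1|W\|^2),
\]
and the second term is zero if $i=1$. By (\ref{trace}), the right side of (\ref{var}) is therefore of the form
\[
\int s^{-m}F_1\,d\nu_a+\int s^{-m-1}F_2\,r_a\,d\theta.
\]
Here $F_1,F_2\geq0$ do not depend on $g$, both are $s^{n-2}$ times a continuous function, and $F_2=0$ if $i=1$. In this form, (\ref{var}) extends to all of $\mathcal{P}$ by Lemma~\ref{transf}. For the given $g$, its right side is non-negative. Integrating over $\lambda$ and using equivariance, we obtain $\Phi K\subseteq\Phi L+x$ with
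\[
x=ia\int_0^1\int_{S^{n-1}}\eta(v)\,v\,dS_{i-1}(K_\lambda,v)\,d\lambda.
\]
This inclusion extends to arbitrary $K\subseteq L$ by approximation. \qed

\sect{Proof of the main results}

We first show that all valuations in $\MVal$ have profiles in $\mathcal{P}$. The next lemma extends an estimate of Dorrek \cit{Dor} from degree one to non-homogeneous valuations. In this section, $C$ denotes constants depending only on the dimension.

\begin{lem}\label{tv}
Let $d\geq2$, $c_0,c_d\in\mathbb{R}$, and let $f_1,\ldots,f_{d-1}$ be smooth zonal functions on $S^{d-1}$. Suppose that
\[
\chi_M=c_0+\sum_{k=1}^{d-1}S_k(M,\cdot)\ast f_k+c_dV(M)
\]
is a support function for every $M\in\K^d$, and that $|\chi_M|\leq A$ for $M\subseteq B$. Then $\|\tr R_{f_k}\|_1\leq CA$ for all $k$.
\end{lem}

\pf Since $\chi_{\lambda B}$ is a polynomial in $\lambda$, the numbers $|c_0|$, $|c_d|$ and $|\int f_k|$ are at most $CA$. Let $\mu_k=\tr R_{f_k}$ and $N=\sum\|\mu_k\|_1$. The $\mu_k$ are centered, and $\int\mu_k=(d-1)\int f_k$.

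Let $\beta$ be smooth and zonal with $|\beta|\leq1$. Subtracting a linear function, we obtain a centered $\beta_0$ with $|\beta_0|\leq C$. There is a smooth zonal $\phi$ with $\tr R_\phi=\beta_0$. The eigenvalues of $R_\phi$ are $\beta_0-(d-2)q$ and, if $d\geq3$,
\[
q=s^{1-d}\int_0^\theta\beta_0ts^{d-2}=-s^{1-d}\int_\theta^\pi\beta_0ts^{d-2}.
\]
So $\|R_\phi\|\leq C$. For $0<\varepsilon\leq1/C$ and $\lambda\in\{1,\ldots,d-1\}$, the function $\lambda(1+\varepsilon\phi)$ is thus the support function of a body $M$ with $V(M)\leq C$. The density of $S_k(M,\cdot)$ is $\lambda^k(1+\frac{k\varepsilon}{d-1}\beta_0+O(\varepsilon^2))$, uniformly in $\beta$. Consequently,
\[
0\leq\tr R_{\chi_M}(e)\leq CA+\frac\varepsilon{d-1}\int\beta\sum_kk\lambda^k\mu_k\,dv+C\varepsilon^2N.
\]
Taking the infimum over $\beta$ gives $\varepsilon\|\sum k\lambda^k\mu_k\|_1\leq CA+C\varepsilon^2N$. The matrix $(k\lambda^k)_{\lambda,k}$ is invertible, so $\varepsilon N\leq CA+C\varepsilon^2N$. A small choice of $\varepsilon$, depending only on $d$, yields $N\leq CA$. \qed

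The following is a refined form of Theorem~\ref{thm2}.

\begin{satz}\label{rep}
For every $\Phi\in\MVal$ there are $c_0,c_n\geq0$ and $g_i\in\mathcal{P}$ such that
\begin{equation}\label{repf}
h(\Phi K,\cdot)=c_0+\sum_{i=1}^{n-1}\Psi_{i,g_i}(K,\cdot)+c_nV(K).
\end{equation}
The measures $\nu$ belonging to the $g_i$ have total variation at most $C\|\Phi\|$.
\end{satz}

\pf Suppose first that the $f_i$ in (\ref{SW}) are smooth. Then Lemma~\ref{transf} gives (\ref{repf}), and we have to prove the bound. Fix $i$ and a subspace $E\ni e$ of dimension $d=m+2$. Let $Q$ be a unit cube in $E^\perp$, so that $\dim Q=i-1$.

For a body $M\subseteq E$, the restriction of $h(\Phi(\lambda Q+M),\cdot)$ to $E$ is a polynomial in $\lambda\geq0$ of degree at most $i-1$. Let $\chi_M$ be its coefficient of $\lambda^{i-1}$. Dividing by $\lambda^{i-1}$ and letting $\lambda\to\infty$ shows that $\chi_M$ is a support function. It is bounded by $C\|\Phi\|$ for $M\subseteq B$. By (\ref{proj}),
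\[
\chi_M=c_0'+\sum_{k=1}^{d-1}c_k'\,S_k^E(M,\cdot)\ast f_{k+i-1}+c_n\mathrm{vol}_d(M),
\]
where $c_0'\in\mathbb{R}$, and where $c_1',\ldots,c_{d-1}'>0$ depend only on $n$ and $i$. On the sphere of $E$, the trace of $R_{f_i}$ is the function $p$ from (\ref{pq}), and $s^{d-2}=s^m$. So Lemma~\ref{tv}, with $k=1$, yields $\int_0^\pi|p|s^md\theta\leq C\|\Phi\|$, as desired.

For general $\Phi$, apply this to the $\Phi^k$ from (\ref{smooth}). Adding multiples of $\cos\theta$, we may assume that their profiles vanish at $0$. By (\ref{gnu}), these profiles are uniformly Lipschitz, so a subsequence converges uniformly. The limits satisfy (\ref{repf}) and the same bound. \qed

\noindent{\it Proof of Theorem \ref{thm2}.} Let $g=g_i$ be as in (\ref{repf}), and write $\nu=\nu^+-\nu^-$ with $\nu^\pm\geq0$. Adding the same point mass at $0$ or $\pi$ to both measures, we arrange that $\int t\,d\nu^\pm=0$. By (\ref{gnu}), $g$ is then a difference of support functions of two bodies of revolution. Now apply (\ref{mv}) and Theorem~\ref{suff} with $a=0$. \qed

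\noindent{\bf Remark} For smooth $f$ we have $\tr R_f=p+(i-1)q$. Hence Theorem~\ref{rep} implies, by approximation, that for every $\Phi\in\MVal$ the measure $\tr R_{f_i}$ has variation $O(\varepsilon^{i-1})$ on polar caps of radius $\varepsilon$. This estimate was proved in \cit{BO1} for homogeneous, weakly monotone $\Phi$.

\vspace{0.3cm}

The next proof contains special cases of two known results. These are the condition of Colesanti, Hug and Saor\'in G\'omez \cit{CHS} for the monotonicity of $K\mapsto\int f\,dS_i(K,\cdot)$, and the theorem of Bernig and Fu \cit{BF} that the homogeneous components of a monotone valuation are monotone.

\vspace{0.3cm}
\noindent{\it Proof of Theorem \ref{thm3}.} Let $\Phi\in\MVal$ be monotone up to translations. By Theorems~\ref{suff} and \ref{rep}, it suffices to verify (\ref{c1}) and (\ref{c2}) for the profiles in (\ref{repf}).

Assume first that the $f_i$ are smooth. For every centered measure $\mu\geq0$, the functional
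\[
\int h(\Phi K,\cdot)\,d\mu=\mu(S^{n-1})(c_0+c_nV(K))+\sum_l\int\mu\ast f_l\,dS_l(K,\cdot)
\]
is monotone in $K$. Its first variation at a body of class $C^\infty_+$ thus has a non-negative density. Every positive definite operator on $e^\perp$ is $R_K(e)$ for some ellipsoid $K$. Hence, for all $R\geq0$,
\[
\mu(S^{n-1})c_n\det R+\sum_l l\,\MD(R[l-1],R_{\mu\ast f_l}(e),I[n-1-l])\geq0.
\]
Fix $i$ and an $(m+1)$-dimensional subspace $W\subseteq e^\perp$. Let $R$ be $\lambda$ times the projection onto $e^\perp\cap W^\perp$, which has rank $i-1$. The determinant and the terms with $l>i$ vanish. Letting $\lambda\to\infty$, we obtain $\tr_WR_{\mu\ast f_i}(e)\geq0$ from (\ref{trace}). By (\ref{hess}), this means that
\begin{equation}\label{chi}
\int\chi\,d\mu\geq0,\qquad\mbox{where}\quad\chi=p\,\|y|W\|^2+(m+1)q\,(1-\|y|W\|^2),
\end{equation}
with $p,q$ formed from $f_i$.

The function $\chi$ is continuous on $S^{n-1}$, and (\ref{chi}) holds for all centered $\mu\geq0$. By the Hahn--Banach theorem, $\chi$ becomes non-negative after adding a linear function. Since $\chi$ is invariant under $y\mapsto-y$, this linear function can be taken to be $(m+1)at$ for some $a$. Choosing $y\in W$ gives $p+(m+1)at\geq0$. If $i\geq2$, choosing $y\perp W$ gives $q+at\geq0$. By Lemma~\ref{transf}, these are (\ref{c1}) and (\ref{c2}).

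For general $\Phi$, apply this to the $\Phi^k$. Integrating (\ref{c1}) over $(0,\pi/2)$ and over $(\pi/2,\pi)$ shows that the numbers $a$ obtained are bounded by $C\|\Phi\|$. So (\ref{c1}) and (\ref{c2}) pass to the limit along a subsequence, as in the proof of Theorem~\ref{rep}.

Finally, let $\Phi\in\MVal_{n-1}$ be arbitrary, so that $m=0$. For $W=\mathbb{R}w$, the convexity of $\Phi^kK$ and (\ref{hess}) give (\ref{chi}) for $\mu=S_{n-1}(K,\cdot)$. By Minkowski's existence theorem, such measures are weakly dense among the centered non-negative measures. The argument above again yields (\ref{c1}) and (\ref{c2}). By Theorem~\ref{suff}, $\Phi$ is monotone up to translations. \qed

\noindent{\it Proof of Theorem \ref{thm1}.} By (\ref{mv}) and Theorem~\ref{suff} with $a=0$, formula (\ref{main}) defines a member of $\MVal$. It is monotone because mixed volumes are.

Conversely, let $\Phi$ be monotone, translation invariant and $\mathrm{SO}(n)$ equivariant. By McMullen's theorem, $h(\Phi\,\cdot\,,u)$ is continuous for each $u$. Pointwise convergence of support functions is uniform, so $\Phi\in\MVal$. In the preceding proof, (\ref{chi}) now holds for all measures $\mu\geq0$, and we may take $a=0$. Thus $g_i''+g_i\geq0$, and (\ref{repf}) and (\ref{mv}) give (\ref{main}). Uniqueness follows by comparing degrees and using the uniqueness of profiles stated in Section~2. \qed

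\sect{A Brunn--Minkowski type inequality}

In this last section we prove Theorem~\ref{thm4}. We say that $f$ \emph{generates} $\Phi\in\MVal_i$ if $h(\Phi K,\cdot)=S_i(K,\cdot)\ast f$ for all $K$. We first derive a necessary condition for (\ref{BM}). The use of oscillating perturbations for such a purpose goes back to \cit{CHS}.

\begin{lem}\label{nec}
Let $i,j\geq2$, and let $\Phi\in\MVal_i$ be generated by a smooth $f$. Suppose that $V_j(\Phi K)>0$ and that {\rm(\ref{BM})} holds, for all bodies $K,L$ of class $C^\infty_+$. Then, for every body of revolution $K$,
\begin{equation}\label{neccond}
\int_{S^{n-1}}\tr R_f\,dS_{j-1}(\Phi K,\cdot)\geq0.
\end{equation}
\end{lem}

\pf By continuity, we may assume that $K$ is of class $C^\infty_+$. Then $R_K(e)$ is a positive multiple of $I$. Let $\varphi=S_{j-1}(\Phi K,\cdot)\ast f$. By (\ref{hess}), the integral in (\ref{neccond}) is $\tr R_\varphi(e)$. Suppose that it is negative.

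Define a symmetric tensor $T$ by $\tr(TA)=\MD(A,R_K[i-2],R_\varphi,I[m])$. Then $\tr T(e)<0$. So there is a linear function $\ell$ such that $\nabla\ell\cdot T\nabla\ell<0$ near $e$. Let $\eta=\phi\cos(k\ell)$, where $\phi\neq0$ is smooth and supported in this neighborhood. For small $|\lambda|$, the function $h(K,\cdot)+\lambda\eta$ is the support function of a body $K_\lambda$ of class $C^\infty_+$. Write
\[
h(\Phi K_\lambda,\cdot)=h(\Phi K,\cdot)+\lambda h_1+\lambda^2h_2+\cdots.
\]
The function $h_1(u)=i\int\eta\,\MD(R_K[i-1],R_{f_u},I[m])\,dv$ is bounded in $C^2$, uniformly in $k$. By the symmetry of mixed volumes,
\begin{align*}
\int h_2\,dS_{j-1}(\Phi K,\cdot)&=\binom i2\int\eta\,\tr(TR_\eta)\,dv\\
&=-\binom i2k^2\int\phi^2\cos^2(k\ell)\,\nabla\ell\cdot T\nabla\ell\,dv+O(k),
\end{align*}
and this tends to $+\infty$ as $k\to\infty$.

Consider the polynomial $F(\lambda)=V_j(\Phi K_\lambda)$. Its derivative $F'(0)$ is bounded in $k$. Up to a term which is quadratic in $h_1$, and hence bounded, $F''(0)$ is a fixed positive multiple of the last integral. For large $k$, the function $F^{1/ij}$ is thus strictly convex near $0$. Since $K_\lambda+K_{-\lambda}=2K$, this contradicts (\ref{BM}). \qed

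To violate (\ref{neccond}), we perturb the projection body operator near the poles. As in Dorrek's construction \cit{Dor} of non-monotone endomorphisms, the perturbation is controlled by an estimate of the type proved by Firey \cit{Fir}. For smooth $K$, $m\geq1$ and $0<\varepsilon\leq\frac12$, we have
\begin{equation}\label{firey}
S_i(K,\{s\leq\varepsilon\})\leq C\varepsilon^mS_i(K,S^{n-1}).
\end{equation}
Indeed, by (\ref{dens}) and $D\subseteq B$, we have $\int_0^\pi s^{-m}X\,d\theta\leq CS_i(K,S^{n-1})$. By (\ref{i1}), $s^{1-m}Y$ is bounded in the same way. Integrating $X+Y$ over $\{s\leq\varepsilon\}$ gives (\ref{firey}).

\vspace{0.3cm}
\noindent{\it Proof of Theorem \ref{thm4}.} Choose a smooth radial function $\gamma$ on $e^\perp$, supported in the unit disk, such that
\[
\int\gamma\,dx=0,\qquad\gamma(0)<0,\qquad\gamma\leq0\ \mbox{ for }\|x\|\leq\tfrac12,\qquad\gamma\geq0\ \mbox{ for }\|x\|\geq\tfrac12.
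\]
By Newton's theorem, $\gamma=\Delta\beta$ for a smooth radial $\beta$ supported in the unit disk. Constants below may depend on $\beta$, but not on $\varepsilon$ or $k$. For small $\varepsilon>0$ let
\[
\zeta_\varepsilon(v)=\varepsilon^{2-m}\beta\big((v|e^\perp)/\varepsilon\big).
\]
This function is smooth, even and zonal. It is supported in $\{s\leq\varepsilon\}$, and $\|R_{\zeta_\varepsilon}\|\leq C\varepsilon^{-m}$. By (\ref{hess}), (\ref{firey}) and continuity, there is a $\delta>0$, independent of $\varepsilon$, such that for all $K$,
\begin{equation}\label{pinch}
\tfrac12S_i(K,S^{n-1})\,I\leq R_{S_i(K,\cdot)\ast(1+\delta\zeta_\varepsilon)}\leq\tfrac32S_i(K,S^{n-1})\,I.
\end{equation}
The function $|t|$ generates a multiple of the projection body operator of order $i$. Therefore the smooth function
\[
f=|t|\ast\eta_k+1+\delta\zeta_\varepsilon
\]
generates an even $\Phi\in\MVal_i$. By (\ref{pinch}), $\Phi K$ has interior points whenever $K$ has.

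We show that (\ref{neccond}) fails for $K=B+[-e,e]$. The measure $S_i(K,\cdot)$ is spherical Lebesgue measure plus a positive multiple of the uniform measure on the equator. So $S_i(K,\cdot)\ast|t|=c+c's$ with $c,c'>0$, and
\[
h(\Phi K,\cdot)=(c+c's)\ast\eta_k+S_i(K,\cdot)\ast(1+\delta\zeta_\varepsilon).
\]
By (\ref{pinch}), the bodies $\Phi K$ have uniformly bounded mean width. For large $k$, the operators $R_{\Phi K}$ are uniformly bounded on $\{|t|<\frac12\}$. The function $\tr R_{|t|\ast\eta_k}$ is non-negative, is supported in this set, and has an integral independent of $k$. Hence, for large $k$,
\begin{equation}\label{bdd}
\int\tr R_{|t|\ast\eta_k+1}\,dS_{j-1}(\Phi K,\cdot)\leq C.
\end{equation}

As $k\to\infty$, the bodies $\Phi K$ converge to a body $K^\varepsilon$. On $\{s<\frac12\}$ its support function is $c_\varepsilon+c's$, where
\[
c_\varepsilon=c+S_i(K,S^{n-1})+\delta\int\zeta_\varepsilon\,dv
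\]
has a positive limit as $\varepsilon\to0$. This is the support function of $c_\varepsilon B+c'D$. On $\{s<\frac12\}$ we thus have
\[
S_{j-1}(K^\varepsilon,\cdot)=\sum_{l=0}^{j-1}\binom{j-1}{l}c_\varepsilon^{\,j-1-l}(c')^lS_l(D,\cdot).
\]
For $l\leq n-2$, the measure $S_l(D,\cdot)$ has the density $\frac{n-1-l}{n-1}s^{-l}$, while $S_{n-1}(D,\cdot)$ consists of two equal atoms at $\pm e$. Substituting $v|e^\perp=\varepsilon x$, we see that
\[
\lim_{\varepsilon\to0}\varepsilon^{l-i}\int\tr R_{\zeta_\varepsilon}\,dS_l(D,\cdot)
\]
is a positive multiple of $\int\gamma\,\|x\|^{-l}dx$ if $l\leq n-2$, and of $\gamma(0)$ if $l=n-1$. These limits are negative for $l\geq1$, because $\int\gamma\,\|x\|^{-l}dx=\int\gamma\,(\|x\|^{-l}-2^l)\,dx$. The term $l=j-1$ dominates, so for some $c''>0$,
\[
\int\tr R_{\zeta_\varepsilon}\,dS_{j-1}(K^\varepsilon,\cdot)=-(c''+o(1))\,\varepsilon^{\,i+1-j}.
\]
For $j\geq i+2$ this tends to $-\infty$. Choose first $\varepsilon$ small and then $k$ large. By (\ref{bdd}) and the weak continuity of area measures, (\ref{neccond}) fails for all $j\in\{i+2,\ldots,n\}$. Lemma~\ref{nec} completes the proof. \qed

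For small $\varepsilon$, the function $p$ of this $f$ is negative at both poles. So (\ref{c1}) fails for every $a$, and $\Phi$ is not monotone up to translations. We do not know whether (\ref{BM}) holds for all monotone $\Phi\in\MVal_i$, but Theorem~\ref{thm1} gives some evidence. Together with the general Brunn--Minkowski theorem for mixed volumes, it shows that $K\mapsto h(\Phi K,u)^{1/i}$ is concave. Hence
\[
h(\Phi((1-\lambda)K+\lambda L),\cdot)\geq h(\Phi K,\cdot)^{1-\lambda}h(\Phi L,\cdot)^\lambda,\qquad0\leq\lambda\leq1.
\]
For even monotone $\Phi$, the case $j=n$ of (\ref{BM}) would therefore follow from the logarithmic Brunn--Minkowski inequality for origin-symmetric bodies, a proof of which has been announced in \cit{OAI}.

\end{document}
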